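\documentclass[oneside,reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\O{\Omega}
\def\g{\nabla}
\def\p{\partial}
\def\Id{\mathrm{Id}}
\def\hW{\widehat W}
\def\hI{\widehat I}
\def\LL{\mathbb L}

\begin{document}
\title{Energy Minimizers in a Slender Elastic Body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study global energy minimizers in three dimensional nonlinear elasticity for rods and plates. The stored energy need not be quasiconvex, and it may blow up as the Jacobian tends to zero. First, for a smooth rod of any length under dead loads, we prove that minimizers exist, are $C^{1,\alpha}$ up to the boundary, have Jacobian bounded away from zero and solve the equilibrium equations. The loads and their resultants must lie below a threshold which does not depend on the length, so large deformations are included. We also obtain an optimal pointwise bound on the strain and a Saint-Venant estimate. Next, we prove existence and regularity in an infinitely long prism with prescribed screw periodicity, assuming only that the mean energy is small. Finally, we treat plates in the Kirchhoff bending regime. For these bodies this answers Ball's questions on existence, smoothness, the Euler--Lagrange equations and positivity of the Jacobian. The proofs rest on a truncation of the energy from below and on a version of the local average estimate of Du, Xin and Yan for subsonic nozzle flows.
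\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the existence and the regularity of energy minimizers in nonlinear elasticity. We concentrate on slender bodies, in which small loads produce large deformations.

Let a body occupy a bounded domain $\O\subset\R^3$ and carry a body force $f$ and a surface traction $t$ with zero total resultant. The energy of a deformation $y\in H^1(\O;\R^3)$ is
\begin{equation}\label{I}
I(y)=\int_\O W(\g y)\,dx-\ell(y),\qquad \ell(y)=\int_\O f\cdot y\,dx+\int_{\p\O}t\cdot y\,dS,
\end{equation}
where $W$ is the stored energy. Formally, a minimizer satisfies the equilibrium equations
\begin{equation}\label{EL}
\int_\O DW(\g y):\g\varphi\,dx=\ell(\varphi)\qquad\text{for all }\varphi\in H^1(\O;\R^3).
\end{equation}
For a realistic material, $W(F)\to\infty$ as $\det F\to0^+$, and $W(F)=\infty$ for $\det F\le0$. An arbitrarily small variation of $y$ may then have infinite energy. This blocks both the derivation of \eqref{EL} and the comparison arguments of regularity theory.

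Ball \cite{B77} proved the existence of minimizers for polyconvex energies. Evans \cite{Ev} and Acerbi and Fusco \cite{AF89} obtained partial regularity, under growth conditions which exclude the behavior just described. Smooth equilibria for small data are given by the implicit function theorem (see \cite{CMW,Va}). Zhang \cite{Zh91} showed, for small prescribed boundary displacements and a class of polyconvex energies, that they are the global minimizers. Later, Neukamm and Sch\"affner \cite{NS} treated periodic composites under small loads. In these last results the deformation is close to one rigid motion. In general it is unknown whether minimizers exist without polyconvexity, whether they are smooth, whether they satisfy \eqref{EL}, and whether their Jacobian stays away from zero. These are Problems 1, 3, 5 and 6 in the survey of Ball \cite{B02}.

The same questions separate the two rigorous theories of slender bodies. One theory assumes that the strain is small \emph{at every point}. Under this hypothesis Breuer and Roseman \cite{BR} extended Toupin's form \cite{To} of Saint-Venant's principle to nonlinear elasticity, and Mielke \cite{Mi}, following Ericksen \cite{Er}, reduced the equilibria of an infinite prism to a rod equation. For plates, see the perturbation theory of Monneau \cite{Mo}. The other theory, due to Friesecke, James and M\"uller \cite{FJM02,FJM06} and Mora and M\"uller \cite{MM03}, deals with minimizing sequences, but controls the strain only \emph{in the mean}. Its results on equilibria either assume linear growth of $DW$ \cite{MM08}, or replace \eqref{EL} by another stationarity condition \cite{DM,MS}. One is thus led to the following problem.

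\begin{problem}\label{P}
Let $\O$ be a rod or a plate, loaded so strongly that it may bend through angles of order one. Does $I$ attain its infimum? Is every minimizer a regular solution of \eqref{EL} whose strain is small at every point?
\end{problem}

We answer Problem \ref{P} affirmatively for bodies with smooth boundary. The scheme comes from the work of Du, Xin and Yan \cite{DXY} on subsonic potential flows in infinitely long nozzles. They truncate the nonlinearity and minimize, which bounds the mean energy of a long piece of the nozzle. Then they test the equation with the potential minus an interpolation of its averages. The interpolation error is a multiple of the conserved mass flux, and so the bound in the mean becomes a bound on every unit piece. A pointwise bound follows, and the truncation is removed.

In a rod, rigid motions take the place of constants, and the force and the moment take the place of the mass flux. Three new difficulties appear. The energy is not convex, so we must truncate it from below in order to recover \emph{global} minimizers. Moser iteration is not available for systems, so we use a small energy regularity theorem up to the free surface. Finally, the moment depends on the unknown shape of the rod, and its obvious bound grows with the length. We control it by a comparison argument on an intermediate scale.

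We now list the hypotheses. Write $d(F)=\operatorname{dist}(F,SO(3))$ and fix $\alpha\in(0,1)$.

\medskip
{\bf Basic assumptions on $W$.} The function $W:\R^{3\times3}\to[0,\infty]$ is Borel, and for some $c_0>0$,
\begin{equation}\label{H}
\left\{\begin{array}{l}
W(RF)=W(F)\ \text{ for }R\in SO(3),\qquad W(\Id)=0,\\
W(F)\ge c_0\,d(F)^2,\\
W\text{ is }C^3\text{ in a neighbourhood of }SO(3).
\end{array}\right.
\end{equation}
No convexity and no upper bound are required.

\medskip
{\bf Basic assumptions on $\O$.} A domain is \emph{$K$-regular} if at each boundary point there are Cartesian coordinates, centered at that point, in which
\[
\O\cap B_{1/K}=\{x\in B_{1/K}:x_3>\gamma(x_1,x_2)\},\qquad \gamma(0)=|\g\gamma(0)|=0,\quad|\g^2\gamma|\le K.
\]
Let $\omega\subset\R^2$ be a bounded Lipschitz domain and $L\ge1$ an integer. A \emph{rod of length $L$} is a $K$-regular domain with a homeomorphism $T:\overline\O\to\overline\omega\times[0,L]$ which is $K$-bi-Lipschitz on each $\O_{a,a+3}$. Here $s=T_3$ is the longitudinal coordinate and $\O_{a,b}=\{x\in\O:a<s(x)<b\}$. The rod may be curved and its cross section may vary.

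\medskip
{\bf The size of the loads.} Put $d\lambda=f\,dx+t\,dS$ and choose points $x_j\in\O_{j,j+1}$, $0\le j<L$. The force and the moment carried by the section $s=j$ are
\[
n_j=\int_{\{s\ge j\}}d\lambda,\qquad m_j=\int_{\{s\ge j\}}\big(y-y(x_j)\big)\times d\lambda .
\]
Thus $n_0=0$. Let $\delta_j$ be $\|f\|_{L^\infty}+\|t\|_{C^\alpha}$, taken over $\{j-1\le s\le j+2\}$, and set
\[
\delta=\max_j\big(\delta_j+|n_j|\big).
\]
This number depends only on the data. Nothing is assumed about the moments.

We call $y$ a \emph{regular equilibrium} if $y\in C^{1,\alpha}(\overline\O)$, $\det\g y\ge\frac12$, the values of $\g y$ lie in the region where $W$ is $C^3$, and \eqref{EL} holds. The main results are the following three theorems.

\begin{theorem}\label{T1}
Let $W$ satisfy \eqref{H} and let $\O$ be a rod. There are positive constants $\delta_*,\beta,C$, depending on $W,K,\omega,\alpha$ but not on $L$, such that the following hold whenever $\delta\le\delta_*$.

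(i) $I$ attains its infimum on $H^1(\O;\R^3)$, and every minimizer is a regular equilibrium.

(ii) Every minimizer satisfies
\[
\sup_\O d(\g y)+\sup_a\,[\g y]_{C^\alpha(\O_{a,a+1})}\le C\sqrt\delta .
\]

(iii) Every minimizer satisfies
\[
d(\g y(x))^2\le C\sum_{j=0}^{L-1}e^{-\beta|s(x)-j|}\big(|n_j|^2+|m_j|^2+\delta_j^2\big),\qquad x\in\overline\O .
\]
\end{theorem}

In the second theorem the deformation is imposed by a constraint, so the force is unknown as well.

\begin{theorem}\label{T2}
Let $W$ satisfy \eqref{H}, let $\p\omega$ be $C^2$, and let $\O=\omega\times\R$. There are $\delta_*,C>0$, depending only on $W,\omega,\alpha$, with the following property. Given $L\ge1$ and a rigid motion $\Gamma$, let $\mathcal A$ be the set of $y\in H^1_{loc}(\overline\O;\R^3)$ with $y(x+Le_3)=\Gamma(y(x))$. Suppose that
\begin{equation}\label{mean}
\inf_{y\in\mathcal A}\ \frac1L\int_{\omega\times(0,L)}W(\g y)\,dx\le\delta^2,\qquad 0<\delta\le\delta_* .
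\end{equation}
Then the infimum is attained. Every minimizer is a regular equilibrium (with $\ell=0$ and test functions of bounded support), and $\sup_\O d(\g y)\le C\sqrt\delta$.
\end{theorem}

For the third theorem let $\Pi_h=\omega\times(-h/2,h/2)$. A \emph{plate} $\O_h\subset\Pi_h$ is obtained by rounding the edges of $\Pi_h$. Precisely, $\O_h$ is a $K$-bi-Lipschitz image of $\Pi_h$, it contains the points of $\Pi_h$ at distance more than $Kh$ from the lateral boundary, and $h^{-1}\O_h$ is $K$-regular.

\begin{theorem}\label{T3}
Let $W$ satisfy \eqref{H}. For all $M,\eta>0$ there is $h_0>0$ with the following property. If $\O=\O_h$ is a plate with $h\le h_0$, and $t=0$, $|f|\le Mh^2$, $\int_{\O_h}f\,dx=0$, then $I$ attains its infimum. Every minimizer is a regular equilibrium with $\sup d(\g y)\le\eta$.
\end{theorem}

\begin{remark}
The exponent in Theorem \ref{T1}(ii) is optimal, and the minimizers can be far from rigid. Take a straight rod along $e_3$, a small ball $B$ at its middle, and $f=\delta e_1(2\chi_B-\chi_{B+Le_3/4}-\chi_{B-Le_3/4})$. Then $\ell$ vanishes on affine maps. Bending the rod into a half circle gives $\inf I\le C/L-c\delta L$. If $\delta=AL^{-2}$ with $A$ large and fixed, a minimizer therefore has $\ell(y)\ge c\delta L/2$, and its distance from every affine map is of order $L$. On the other hand, Theorem \ref{rig} applied to consecutive pieces gives $\ell(y)\le C\delta L^2\sup d(\g y)$. Hence $\sup d(\g y)\ge c\sqrt\delta$.
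\end{remark}

\begin{remark}
The regime of the elastica \cite{MM03} is $\delta\sim L^{-2}$, so Theorem \ref{T1} allows loads larger by a factor of order $L^2$. If the loads act only on $\{s<1\}$, then (iii) gives $d(\g y)\le C\delta e^{-\beta s/2}$. This is Saint-Venant's principle for minimizers, with no a priori hypothesis on the strain. For large $L$, Theorem \ref{T2} covers a bar closed into a ring ($\Gamma$ the identity) and Euler buckling of any amplitude ($\Gamma(x)=x+\kappa Le_3$, $0<\kappa<1$).
\end{remark}

\begin{remark}
Ball's problems for arbitrary bodies and loads are not solved here. We do not treat sharp edges or clamped faces, and, as in \eqref{I}, contact between distant parts of the body is ignored. To our knowledge, the theorems above are new even for polyconvex energies which blow up as $\det F\to0^+$.
\end{remark}

The rest of the paper is arranged as follows. Section 2 collects preliminaries. Theorem \ref{T1} is proved in Section 3 in six steps: we truncate $W$; solve the truncated problem; show that small local energy implies regularity; bound the energy on pieces of length $\delta^{-1/2}$; prove the local average estimate; and remove the truncation. Sections 4 and 5 treat prisms and plates.

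Throughout, $C$ and $c$ are positive constants depending only on $W,K,\omega,\alpha$, and in Section 5 also on $M$. A rigid motion is a map $x\mapsto Rx+p$ with $R\in SO(3)$. We write $U_r=U_r(x)=\O\cap B_r(x)$, and $\nu$ is the outer unit normal.

\section{Preliminaries}

\subsection{Uniform rigidity inequality}
We use the following theorem of Friesecke, James and M\"uller \cite{FJM02,FJM06}.

\begin{theorem}\label{rig}
Let $U\subset\R^3$ be a bounded Lipschitz domain. For each $y\in H^1(U;\R^3)$ there is $R\in SO(3)$ with
\[
\|\g y-R\|_{L^2(U)}\le C(U)\,\|d(\g y)\|_{L^2(U)}.
\]
The constant is invariant under dilations. It is uniform over bi-Lipschitz images of $U$ with bounded constants.
\end{theorem}

The constants in the Poincar\'e, trace and extension theorems are uniform in the same sense, after scaling. This applies to the pieces $\O_{j,j+1}$ and $\O_{j-1,j+1}$ of a rod. It also applies to $U_r(x)$ in a $K$-regular domain, for $x\in\overline\O$ and $r\le r_K$, where $r_K<1/2$ depends only on $K$. Indeed, such a set is star-shaped with respect to a ball of radius $r/8$.

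\subsection{Basic properties of $W$}
Let $\LL=D^2W(\Id)$. By \eqref{H}, $DW(\Id)=0$, the matrix $\LL H$ is symmetric, and $\LL H:H\ge c|\operatorname{sym}H|^2$. Near $SO(3)$ we have $|DW(F)|\le Cd(F)$, and $DW(F)F^T$ is symmetric.

\begin{lemma}\label{mono}
If $\eta$ is small, $d(F)\le\eta$ and $R\in SO(3)$, then
\[
DW(F):(F-R)\ge c\,d(F)^2-C\eta|F-R|^2 .
\]
\end{lemma}

\begin{proof}
By frame indifference we may take $F$ symmetric with $|F-\Id|=d(F)$. Then $DW(F)=\LL(F-\Id)+O(d(F)^2)$. Write $F-R=(F-\Id)+(\Id-R)$. The claim follows from $\operatorname{sym}(\Id-R)=\frac12(\Id-R)^T(\Id-R)$, $d(F)\le|F-R|$ and $|\Id-R|\le2|F-R|$.
\end{proof}

The next lemma is related to \cite{CDKM}. It allows test functions which do not vanish on $\p\O$.

\begin{lemma}\label{coer}
Let $V$ be continuous and frame indifferent, with $cd^2\le V\le Cd^2$ and $V=W$ near $SO(3)$. Put
\[
G_A(H)=V(A+H)-W(A)-DW(A):H .
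\]
There is $\eta>0$ such that, for $d(A)\le\eta$, we have $|G_A(H)|\le C|H|^2$ and
\begin{equation}\label{co}
\int_UG_A(\g\varphi)\,dx\ge c\int_U|\g\varphi|^2dx .
\end{equation}
Here either $U=(0,1)^3$ and $\varphi\in H^1_0(U)$, or $U=U_r$ with $r\le r_K$ and $\varphi\in H^1(U_r)$ vanishes outside $U_{3r/4}$.
\end{lemma}

\begin{proof}
The upper bound follows from Taylor's formula for small $H$ and from the growth of $V$ otherwise. For \eqref{co} we may assume $|A-\Id|\le\eta$. We claim that
\begin{equation}\label{pt}
G_A(H)\ge c\,d(\Id+H)^2-C\sqrt\eta\,|H|^2 .
\end{equation}
If $|H|\le\sqrt\eta$, then $G_A(H)\ge G_{\Id}(H)-C\eta|H|^2$ because $D^2W$ is Lipschitz, and $G_{\Id}(H)=W(\Id+H)$. If $|H|\ge\sqrt\eta$, then $G_A(H)\ge c\,d(\Id+H)^2-C\eta^2-C\eta|H|$. So \eqref{pt} holds in both cases.

By Theorem \ref{rig}, $\|\Id+\g\varphi-R\|_{L^2(U)}\le C\|d(\Id+\g\varphi)\|_{L^2(U)}$ for some rotation $R$. Now $\g\varphi$ either has mean zero or vanishes on a fixed fraction of $U$. Hence the same bound holds for $\Id-R$, and so for $\g\varphi$. Integrating \eqref{pt} with $\eta$ small gives \eqref{co}.
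\end{proof}

\section{The existence of regular minimizers in a rod}

We cannot vary a minimizer of $I$, and we do not yet know that one exists. We therefore work with a smaller functional of quadratic growth, and show at the end that the two functionals have the same minimizers. Lower bounds which agree with $W$ near $SO(3)$ were used for this purpose in \cite{FT,CDKM,NS}.

\subsection{A small strain truncation}
Let $0\le\chi\le1$ be a continuous function of $d(F)$, equal to $1$ near $SO(3)$, with compact support in the region where $W$ is $C^3$. Set $W_1=\chi W+(1-\chi)c_0d^2$, with $\chi W=0$ where $\chi=0$. Then $c_0d^2\le W_1\le\min\{W,Cd^2\}$. Define
\[
\hW(F)=\inf\Big\{\int_{(0,1)^3}W_1(F+\g\varphi)\,dx:\ \varphi\in W^{1,\infty}_0((0,1)^3;\R^3)\Big\}.
\]
This is the quasiconvex envelope of $W_1$ \cite{Da}. It is continuous, rank-one convex and frame indifferent. From now on $G_A$ refers to $V=\hW$. The properties \eqref{tr} below are known \cite{Zh97,CDKM}; we include the short proof.

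\begin{lemma}
There is $\eta_0>0$ such that
\begin{equation}\label{tr}
cd^2\le\hW\le\min\{W,Cd^2\},\qquad \hW=W\ \text{ on }\{d\le2\eta_0\},
\end{equation}
and $W$ is $C^3$ on $\{d\le2\eta_0\}$. For $d(A)\le\eta_0$, Lemma \ref{coer} holds and
\begin{equation}\label{lip}
|G_A(H)-G_A(H')|\le C(|H|+|H'|)\,|H-H'| .
\end{equation}
\end{lemma}

\begin{proof}
Theorem \ref{rig} and Jensen's inequality give $\int W_1(F+\g\varphi)\ge c|F-R|^2\ge c\,d(F)^2$. Lemma \ref{coer} with $V=W_1$ shows that $\varphi=0$ attains the infimum when $d(F)$ is small. This proves \eqref{tr}. We may now apply Lemma \ref{coer} to $\hW$, decreasing $\eta_0$ if necessary. Finally, $G_A$ is convex in each entry of $H$ and is bounded by $C\rho^2$ on $\{|H|\le2\rho\}$. So its Lipschitz constant on $\{|H|\le\rho\}$ is at most $C\rho$ \cite[Chapter 2]{Da}.
\end{proof}

\subsection{The truncated problem}
Let $\hI$ be the functional \eqref{I} with $\hW$ in place of $W$. Since $\ell$ vanishes on constants, $\hI$ is coercive on maps of mean zero. It is weakly lower semicontinuous on $H^1$, because $\hW$ is quasiconvex and $0\le\hW\le C(1+|F|^2)$ \cite{AF84}. Hence $\hI$ has a minimizer.

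\begin{lemma}\label{remove}
If every minimizer of $\hI$ satisfies $d(\g y)\le\eta_0$, then $I$ and $\hI$ have the same minimizers, and these satisfy \eqref{EL}.
\end{lemma}

\begin{proof}
Let $y$ minimize $\hI$. Then $I(y)=\hI(y)\le\hI(z)\le I(z)$ for all $z$, so $y$ minimizes $I$. If $z$ also minimizes $I$, equality holds throughout, so $z$ minimizes $\hI$. Since $d(\g y)\le\eta_0$, we may differentiate in Lipschitz directions. Then \eqref{EL} follows by density.
\end{proof}

\subsection{$C^{1,\alpha}$ regularity for small local energy}
In this subsection $\O$ is any $K$-regular domain. We assume only that $y$ minimizes the truncated energy under variations which vanish outside a set $U_{r_K}(x)$. We adapt the blow-up method of \cite{Ev,AF89} to the traction condition. For $x\in\overline\O$ and $r\le r_K$ put
\[
A_r=\fint_{U_r}\g y,\quad X_r=\Big(\fint_{U_r}|\g y-A_r|^2\Big)^{1/2},\quad
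\mu_r=\|f\|_{L^\infty(U_r)}+\|t\|_{C^\alpha(\p\O\cap B_r)} .
\]
Let $u$ be $y$ minus an affine map with gradient $A$, where $d(A)\le\eta_0$, and let $g_A=DW(A)\nu-t$. By the divergence theorem, minimality reads
\begin{equation}\label{min}
\int_{U_r}\big[G_A(\g u+\g\varphi)-G_A(\g u)\big]dx+\int_{\p\O}g_A\cdot\varphi\,dS-\int_{U_r}f\cdot\varphi\,dx\ge0
\end{equation}
for all $\varphi\in H^1(\O)$ vanishing outside $U_r$.

\begin{lemma}\label{cacc}
(Caccioppoli inequality.) With $\Lambda=\sup_{\p\O\cap B_r}|g_A|+r\mu_r$,
\[
\fint_{U_{r/2}}|\g u|^2\le\frac C{r^2}\fint_{U_r}|u|^2+C\Lambda^2 .
\]
\end{lemma}

\begin{proof}
Let $r/2\le\rho<\rho'\le3r/4$, and let $\zeta$ be a cut-off function between $B_\rho$ and $B_{\rho'}$. Apply \eqref{co} to $\zeta u$ and \eqref{min} to $\varphi=-\zeta u$. On $U_\rho$ we have $\zeta u=u$, and on $U_{\rho'}\setminus U_\rho$ we use $|G_A(H)|\le C|H|^2$. By the trace and Poincar\'e inequalities, the last two terms of \eqref{min} are bounded by $C\Lambda r^{3/2}\|\g(\zeta u)\|_{L^2}$. Therefore
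\[
\int_{U_\rho}|\g u|^2\le C\int_{U_{\rho'}\setminus U_\rho}|\g u|^2+\frac C{(\rho'-\rho)^2}\int_{U_r}|u|^2+Cr^3\Lambda^2 .
\]
Filling the hole and using the iteration lemma \cite[Chapter V, Lemma 3.1]{Gi} completes the proof.
\end{proof}

\begin{lemma}\label{decay}
(Decay of the excess.) There are $\theta\in(0,\frac18)$, $\eta_1>0$ and $C_1$ such that, if $r+X_r+d(A_r)\le\eta_1$, then
\[
X_{\theta r}\le\tfrac12\theta^\alpha X_r+C_1r^\alpha\big(d(A_r)+\mu_r\big).
\]
\end{lemma}

\begin{proof}
Fix $\theta$, to be chosen below, and suppose that no $\eta_1,C_1$ work. Then there are domains, loads, maps $y_k$, centers $x_k$ and radii $r_k$ whose quantities $A_k,X_k,\mu_k$ satisfy $r_k+X_k+d(A_k)\to0$ and
\begin{equation}\label{contra}
X_{\theta r_k}>\tfrac12\theta^\alpha X_k+k\,r_k^\alpha\big(d(A_k)+\mu_k\big).
\end{equation}
Since $X_{\theta r_k}\le C\theta^{-3/2}X_k$, we have $X_k>0$ and $r_k^\alpha(d(A_k)+\mu_k)=o(X_k)$. Rotating $y_k$ and the loads, we may assume $A_k\to\Id$. Define
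\[
v_k(z)=\frac{y_k(x_k+r_kz)-r_kA_kz-c_k}{r_kX_k},
\]
with $c_k$ chosen so that $v_k$ has mean zero. Extend $v_k$ to $B_1$ with bounded $H^1$ norm. Along a subsequence, $v_k\to v$ weakly in $H^1$ and strongly in $L^2$. The rescaled domains converge to the intersection $U$ of $B_1$ with a half space, with outer normal $\nu_0$.

\emph{Step 1. The traction.} If the boundary avoids $B_{r_k/2}(x_k)$ along a subsequence, no boundary terms occur below, and this step is omitted. Otherwise, the oscillation of $g_{A_k}$ on $\p\O\cap B_{r_k}$ is at most $Cr_kd(A_k)+Cr_k^\alpha\mu_k=o(X_k)$. Let $\bar g_k$ be one of its values. In \eqref{min} take $\varphi=-\kappa r_k\zeta((x-x_k)/r_k)\bar g_k$, where $0\le\zeta\in C_0^\infty(B_1)$ equals $1$ on $B_{3/4}$. This gives
\[
c\kappa|\bar g_k|^2\le C\big(X_k^2+\kappa^2|\bar g_k|^2\big)+\kappa|\bar g_k|\,o(X_k).
\]
For a small fixed $\kappa>0$ we get $|\bar g_k|\le CX_k$. So, along a subsequence, $g_{A_k}/X_k$ converges uniformly to a constant vector $g$ with $|g|\le C$.

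\emph{Step 2. The limit equation.} In \eqref{min} take $\varphi=r_kX_k\psi((x-x_k)/r_k)$ with $\psi\in C_0^\infty(B_{1/2})$, and divide by $r_k^3X_k^2$. Where $X_k|\g v_k|\le\eta_0/2$, the first integrand becomes
\[
D^2W(A_k)\big(\g v_k+\tfrac12\g\psi\big):\g\psi+O\big(X_k(1+|\g v_k|^2)\big).
\]
The remaining set has measure $O(X_k^2)$. On it the integrand is $O(1+|\g v_k|)$ by \eqref{lip}, so its contribution tends to zero. The body force contributes $O(r_k\mu_k/X_k)=o(1)$. We pass to the limit and replace $\psi$ by small multiples of $\pm\psi$, to find
\[
\int_U\LL\g v:\g\psi\,dz+\int_{\p U\cap B_{1/2}}g\cdot\psi\,dS=0 .
\]
This is the system of linear elasticity with constant coefficients and constant traction on a plane. Its interior and boundary estimates give $\|v\|_{C^2(\overline U\cap B_{1/4})}\le C$.

\emph{Step 3. Conclusion.} Let $A_k'=A_k+X_k\g v(0)$. If the boundary meets $B_{2\theta r_k}(x_k)$ for infinitely many $k$, the limit plane meets $\overline B_{2\theta}$. On that plane $(\LL\g v)\nu_0+g=0$, and hence
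\[
X_k^{-1}g_{A_k'}=g+(\LL\g v(0))\nu_0+o(1)=O(\theta)+o(1).
\]
Apply Lemma \ref{cacc} on $U_{2\theta r_k}$, with the affine map corresponding to $v(0)+\g v(0)z$. Since $|v-v(0)-\g v(0)z|\le C\theta^2$ on $U\cap B_{2\theta}$, we obtain $\limsup X_{\theta r_k}/X_k\le C_*\theta$, with $C_*$ independent of $\theta$. This contradicts \eqref{contra} once $C_*\theta<\frac12\theta^\alpha$.
\end{proof}

\begin{proposition}\label{reg}
For each sufficiently small $r_0$ there are $\varepsilon_0,C>0$ with the following property. If $x_0\in\overline\O$ and
\[
\varepsilon:=\|d(\g y)\|_{L^2(U_{2r_0}(x_0))}+\mu_{2r_0}\le\varepsilon_0,
\]
then $y$ is $C^{1,\alpha}$ on the closure of $U_{r_0/2}(x_0)$, and there $d(\g y)+[\g y]_{C^\alpha}\le C\varepsilon$.
\end{proposition}

\begin{proof}
Take any center in the closure of $U_{r_0}(x_0)$. Put
\[
Y_i=\theta^{-\alpha i}X_{\theta^ir_0},\qquad \sigma_i=\varepsilon+\max_{l\le i}d(A_{\theta^lr_0}).
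\]
Theorem \ref{rig} gives $Y_0+\sigma_0\le C(r_0)\varepsilon$. As long as Lemma \ref{decay} applies, $Y_{i+1}\le\frac12Y_i+Cr_0^\alpha\sigma_i$, and so $Y_{i+1}\le Y_0+Cr_0^\alpha\sigma_i$. Since $|A_{\theta r}-A_r|\le CX_r$, it follows that
\[
\sigma_{i+1}\le\sigma_0+CY_0+Cr_0^\alpha\sigma_i ,
\]
with $C$ independent of $r_0$. If $Cr_0^\alpha\le\frac12$, then $Y_i+\sigma_i\le C(r_0)\varepsilon$. For $r_0$ and then $\varepsilon_0$ small, Lemma \ref{decay} thus applies at every step, by induction. Hence $X_r\le C\varepsilon r^\alpha$ and $d(A_r)\le C\varepsilon$ for all $r\le r_0$ and all such centers. Campanato's theorem \cite[Chapter III]{Gi} gives the result.
\end{proof}

We fix $r_0$ so small that, in a rod, $s$ varies by less than $1$ on each $U_{2r_0}(x)$.

\subsection{Average estimate}
We return to the rod. Let $y$ minimize $\hI$, and write
\[
E(a,b)=\int_{\O_{a,b}}d(\g y)^2dx .
\]
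If $\delta=0$, the minimizers are rigid motions. So let $\delta>0$, and set $k_0=\lceil\delta^{-1/2}\rceil$.

\begin{proposition}\label{avg}
If $\delta$ is small, then $E(0,L)\le C\delta L$ and
\begin{equation}\label{win}
E(j-k_0,j+k_0)\le C\sqrt\delta\qquad\text{for all integers }0\le j\le L .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. The work of the loads.} For $\varphi\in H^1(\O)$ let $\varphi_j$ be its mean on $\O_{j,j+1}$. Let $Z_j=\{j\le s<j+1\}$, with $\{s=L\}$ added to $Z_{L-1}$. Summation by parts gives
\[
\ell(\varphi)=\sum_{j=0}^{L-1}\int_{Z_j}(\varphi-\varphi_j)\cdot d\lambda+\sum_{j=1}^{L-1}n_j\cdot(\varphi_j-\varphi_{j-1}).
\]
The Poincar\'e and trace inequalities in $W^{1,1}$ now yield
\begin{equation}\label{work}
|\ell(\varphi)|\le C\delta\,\|\g\varphi\|_{L^1(\O)} .
\end{equation}
Comparison with the identity gives $cE(0,L)\le C\delta(L+E(0,L))$, which is the first claim.

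\emph{Step 2. A competitor.} Let $a=j-k$, $b=j+k$ and $E_k=E(a,b)$, for an integer $k\ge1$. Suppose first that $a\ge1$ and $b\le L-1$. By Theorem \ref{rig} there are rigid motions $P^\pm$, with rotations $R^\pm$, such that
\[
\|y-P^-\|^2_{H^1(\O_{a-1,a})}+\|y-P^+\|^2_{H^1(\O_{b,b+1})}\le C(E_{k+1}-E_k).
\]
Choose rotations $R_a=R^-,R_{a+1},\dots,R_b=R^+$ with $|R_{i+1}-R_i|\le C/k$. Let $P_a=P^-$, and let $P_{i+1}$ be the rigid motion with rotation $R_{i+1}$ which agrees with $P_i$ at $x_i$. Then $P_b=P^++\xi$ for some $\xi\in\R^3$. Define
\begin{equation}\label{interp}
z=(i+1-s)P_i+(s-i)P_{i+1}\qquad\text{on }\O_{i,i+1},
\end{equation}
for $a\le i<b$. Let $z=y$ for $s\le a-1$ and $z=y+\xi$ for $s\ge b+1$. On the two remaining pieces interpolate linearly in $s$, from $y$ to $P_a$ and from $P_b$ to $y+\xi$. Since $|\g z-R_i|\le C/k$ on $\O_{i,i+1}$,
\begin{equation}\label{cost}
\int_{\O_{a-1,b+1}}d(\g z)^2dx\le C(E_{k+1}-E_k)+C/k .
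\end{equation}
If $a\le0$ and $b<L$, take all $P_i=P^+$. If $a>0$ and $b\ge L$, take all $P_i=P^-$. If $a\le0$ and $b\ge L$, let $z$ be the identity. In every case \eqref{cost} holds, and $\g z=\g y$ outside $\O_{a-1,b+1}$.

\emph{Step 3. Iteration.} We have $|\g y-\g z|\le C(1+d(\g y)^2+d(\g z)^2)$. So $\hI(y)\le\hI(z)$, together with \eqref{tr}, \eqref{work} and \eqref{cost}, gives
\begin{equation}\label{hole}
cE_{k+1}\le C(E_{k+1}-E_k)+C/k+C\delta(k+E_{k+1}).
\end{equation}
For small $\delta$ it follows that $E_k\le\vartheta E_{k+1}+C(1/k+\delta k)$ with a fixed $\vartheta<1$. The sequence $E_k$ is bounded. Hence
\[
E_{k_0}\le C\sum_{i\ge0}\vartheta^i\Big(\frac1{k_0}+\delta(k_0+i)\Big)\le C\sqrt\delta .\qedhere
\]
\end{proof}

\subsection{Local average estimate}
Proposition \ref{avg} says that the energy density is $O(\delta)$ on average over long pieces. To pass to unit pieces we use the fluxes, as in \cite{DXY}. With $S=DW(\g y)$, put
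\[
\mathcal N_j=\int_{\O_{j,j+1}}S\g s\,dx,\qquad
\mathcal M_j=\int_{\O_{j,j+1}}\big(y-y(x_j)\big)\times S\g s\,dx .
\]

\begin{proposition}\label{lae}
There are $\eta_2,\beta>0$ such that every solution of \eqref{EL} with $d(\g y)\le\eta_2$ satisfies
\[
E(s_0-2,s_0+2)\le C\sum_je^{-\beta|s_0-j|}\big(|\mathcal N_j|^2+|\mathcal M_j|^2+\delta_j^2\big)\qquad\text{for all }s_0 .
\]
\end{proposition}

\begin{proof}
Let $P_j$, with rotation $R_j$, now be the rigid motion approximating $y$ on $\O_{j-1,j+1}$ given by Theorem \ref{rig} and the Poincar\'e inequality. Put $\varepsilon_j=E(j-1,j+2)^{1/2}$, so that $\varepsilon_j\le C\eta_2$. Then
\begin{equation}\label{near}
\|y-P_j\|_{H^1(\O_{j,j+1})}+\|y-P_{j+1}\|_{H^1(\O_{j,j+1})}+|R_{j+1}-R_j|\le C\varepsilon_j .
\end{equation}
Define $z$ by \eqref{interp} on the whole rod. Let $w(s)=e^{-\beta|s-s_0|}$ with $\beta\le1$, and test \eqref{EL} with $w(s)(y-z)$. By \eqref{near} and the trace inequality,
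\begin{equation}\label{test}
\int_\O w\,S:\g(y-z)\,dx\le C\sum_jw(j)\big(\beta\varepsilon_j^2+\delta_j\varepsilon_j\big).
\end{equation}
On $\O_{j,j+1}$,
\[
\g(y-z)=(j+1-s)(\g y-R_j)+(s-j)(\g y-R_{j+1})-(P_{j+1}-P_j)\otimes\g s .
\]
By Lemma \ref{mono}, the first two terms contribute at least $w(j)\big(cE(j,j+1)-C\eta_2\varepsilon_j^2\big)$ to the left side of \eqref{test}.

The third term is a flux, up to a cubic error. Let $Q=R_{j+1}R_j^T$. Then
\[
P_{j+1}-P_j=p+(Q-\Id)\big(P_j-y(x_j)\big)
\]
with a constant vector $p$, and $|p|\le C\varepsilon_j$ by \eqref{near}. The matrix $Q-\Id$ differs by $O(\varepsilon_j^2)$ from its skew part, which is the vector product with some $q$, $|q|\le C\varepsilon_j$. Using \eqref{near} again, we get
\[
\big\|P_{j+1}-P_j-p-q\times(y-y(x_j))\big\|_{L^2(\O_{j,j+1})}\le C\varepsilon_j^2 .
\]
Consequently
\[
\int_{\O_{j,j+1}}w\,S\g s\cdot(P_{j+1}-P_j)\,dx=w(j)\Big(p\cdot\mathcal N_j+q\cdot\mathcal M_j+O\big((\beta+\eta_2)\varepsilon_j^2\big)\Big).
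\]
Since $\sum w(j)\varepsilon_j^2\le C\sum w(j)E(j,j+1)$, we arrive at
\[
\sum_jw(j)\varepsilon_j^2\le C(\beta+\eta_2)\sum_jw(j)\varepsilon_j^2+C\sum_jw(j)\varepsilon_j\big(|\mathcal N_j|+|\mathcal M_j|+\delta_j\big).
\]
Choose $\beta$ and $\eta_2$ small and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Let $y$ be any minimizer of $\hI$. By \eqref{win}, Proposition \ref{reg} applies at every point, with $\varepsilon\le C\delta^{1/4}$. So $y\in C^{1,\alpha}(\overline\O)$ and $d(\g y)\le C\delta^{1/4}$. For small $\delta_*$ this gives $\det\g y\ge\frac12$ and $d(\g y)\le\min\{\eta_0,\eta_2\}$. Lemma \ref{remove} proves (i).

Next, let $\chi_j=\min\{(s-j)^+,1\}$ and test \eqref{EL} with $\chi_j\big(p+q\times(y-y(x_j))\big)$, where $p,q\in\R^3$. Since $S(\g y)^T$ is symmetric, only the term containing $\g\chi_j$ survives on the left. Hence
\begin{equation}\label{bal}
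|\mathcal N_j-n_j|+|\mathcal M_j-m_j|\le C\delta_j .
\end{equation}
Propositions \ref{lae} and \ref{reg} now give (iii). They give the same bound for the square of the H\"older seminorm of $\g y$ on $U_{r_0/2}(x)$.

It remains to bound the moments. Since $|\g y|\le C$,
\[
|m_j-m_{j+1}|=\Big|\int_{Z_j}(y-y(x_j))\times d\lambda+\big(y(x_{j+1})-y(x_j)\big)\times n_{j+1}\Big|\le C\delta .
\]
For each $j$ there is $i\in\{0,\dots,L-1\}$ with $|i-j|\le k_0$ and $E(i,i+1)\le C\delta$. This follows from $E(0,L)\le C\delta L$ if $L\le k_0$, and from \eqref{win} otherwise. As $|S|\le Cd(\g y)$, we have $|\mathcal M_i|\le C\sqrt\delta$. Thus, by \eqref{bal},
\[
|m_j|\le|m_i|+C\delta k_0\le C\sqrt\delta .
\]
Inserting this in the bounds of the previous paragraph proves (ii). \qed

\begin{remark}
If $\p\O$, $f$ and $t$ are $C^\infty$, and $W$ is $C^\infty$ near $SO(3)$, then difference quotients and the Schauder estimates for the linearized traction problem give $y\in C^\infty(\overline\O)$.
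\end{remark}

\section{Minimizers in an infinitely long prism}

In this section we prove Theorem \ref{T2}. The competitor of Proposition \ref{avg} violates the constraint by the translation $\xi$. We repair this by spreading $\xi$ over a whole period.

\begin{proof}[Proof of Theorem \ref{T2}]
Use $s=\lfloor L\rfloor x_3/L$ as longitudinal coordinate and rename $\lfloor L\rfloor$ as $L$. The period is then an integer. Let $Q$ be the rotation of $\Gamma$. A bound on $\g y$ in $L^2(\O_{0,L})$ and the constraint bound the mean of $y$ up to vectors fixed by $Q$, and these can be subtracted. So $\int_{\O_{0,L}}\hW(\g y)$ has a minimizer in $\mathcal A$.

Let $y$ be any such minimizer. By \eqref{mean} and \eqref{tr}, $E(a,a+L)\le C\delta^2L$ for all $a$. A variation supported in a small ball extends by the rule $\varphi(x+\text{period})=Q\varphi(x)$, so Proposition \ref{reg} applies to $y$.

\emph{Step 1. Estimate \eqref{win} holds for all $j\in\mathbb Z$.} If $L\le\delta^{-3/2}$, then $E_{k_0}\le C\delta^2(L+k_0)\le C\sqrt\delta$. So let $L>\delta^{-3/2}$. For $2k+2\le L$, construct $z$ and $\xi$ as in Proposition \ref{avg}, on the period $\O'=\O_{a-1,a-1+L}$. Integrating $\p_3(z-y)$ and using \eqref{cost}, we find
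\[
|\xi|\le C\big(k+\sqrt{kE_{k+1}}\big),\qquad \int_{\O'}d(\g z)^2dx\le C(\delta^2L+1/k).
\]
The map $z-\xi(s-a+1)/L$ agrees with $y$ at both ends of $\O'$, so it extends to an element of $\mathcal A$. Taking for $A$ in \eqref{lip} a rotation nearest to $F$, we get
\[
|\hW(F+H)-\hW(F)|\le C\big(d(F)+|H|\big)|H| .
\]
The correction of $z$ therefore costs at most
\[
C|\xi|\big(\delta+(kL)^{-1/2}\big)+C\frac{|\xi|^2}L\le C\Big(\delta(k+E_{k+1})+\frac1k+\frac{k^2}L\Big),
\]
where we used $E_{k+1}\le C\delta^2L$. Thus \eqref{hole} holds with the extra term $Ck^2/L$, and
\[
E_k\le\vartheta E_{k+1}+C\big(1/k+\delta k+k^2/L\big).
\]
For small $\delta$ we have $k_0\le L/4$. Iterating from $k_0$ to $\lfloor L/2\rfloor-1$ gives
\[
E_{k_0}\le C\vartheta^{L/4}\delta^2L+C\big(1/k_0+\delta k_0+k_0^2/L\big)\le C\sqrt\delta .
\]

\emph{Step 2. Removal of the truncation.} By Proposition \ref{reg}, $y$ is $C^{1,\alpha}$ and $d(\g y)\le C\delta^{1/4}$. The proof of Lemma \ref{remove} shows that the original and the truncated problems have the same minimizers, and that these are regular equilibria.

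\emph{Step 3. The fluxes.} Test the equation with $(\chi_j-\chi_{j+1})(p+q\times y)$. We find that $\mathcal N_j=\mathcal N$ does not depend on $j$, and that
\[
\mathcal M_j-\mathcal M_{j+1}=\big(y(x_{j+1})-y(x_j)\big)\times\mathcal N .
\]
Some unit piece has energy at most $C\delta^2$, so $|\mathcal N|\le C\delta$. By Step 1, within distance $k_0$ of any $j$ there is a unit piece with energy at most $C\delta$. Hence $|\mathcal M_j|\le C\sqrt\delta+C\delta k_0\le C\sqrt\delta$.

The proof of Proposition \ref{lae} is valid in the prism, because $S$ is bounded and the test function decays exponentially with its gradient. So $E(j-2,j+2)\le C\delta$ for all $j$. Proposition \ref{reg} then gives $d(\g y)\le C\sqrt\delta$.
\end{proof}

\section{Minimizers in a thin plate}

In units of the thickness, the total bending energy of a plate is of order one. To apply Proposition \ref{reg} we must show that it does not concentrate. For a map $y$ on $\Pi_h$ or $\O_h$, write $\tilde y(x',x_3)=y(x',hx_3)$. We use the following result of Friesecke, James and M\"uller \cite[Theorems 4.1 and 6.1]{FJM02}, whose hypotheses hold for $\hW$ by \eqref{tr}.

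\begin{theorem}\label{gamma}
There is a positive definite quadratic form $Q_2$ on symmetric $2\times2$ matrices with the following properties. Let $\omega'\subset\R^2$ be a bounded Lipschitz domain, and let $J_h(y)=h^{-3}\int_{\omega'\times(-h/2,h/2)}\hW(\g y)\,dx$.

(a) If $J_h(y_h)$ is bounded as $h\to0$, then, up to constants and along a subsequence, $\tilde y_h\to u(x')$ in $H^1$. The limit $u\in H^2(\omega';\R^3)$ is an isometric immersion, and $\liminf J_h(y_h)\ge\frac1{24}\int_{\omega'}Q_2(\mathrm{II}_u)\,dx'$, where $\mathrm{II}_u$ is the second fundamental form.

(b) For each isometric immersion $u\in H^2(\omega';\R^3)$ there are $z_h$ with $\tilde z_h\to u$ in $H^1$ and $J_h(z_h)\to\frac1{24}\int_{\omega'}Q_2(\mathrm{II}_u)\,dx'$.
\end{theorem}

\begin{proposition}\label{nonc}
Let $h\to0$ along a sequence, let the plates and loads be as in Theorem \ref{T3}, and let $y_h$ minimize $\hI$. Then
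\[
\sup_x\ h^{-3}\int_{\O_h\cap B_h(x)}\hW(\g y_h)\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
It is enough to find a subsequence with this property. Normalize $y_h$ to have mean zero. The Poincar\'e constants of $\Pi_h$, and hence of $\O_h$, are bounded. Comparison with the identity gives
\[
\|d(\g y_h)\|_{L^2}^2\le Ch^{5/2}\big(h^{1/2}+\|d(\g y_h)\|_{L^2}\big).
\]
So $\int_{\O_h}\hW(\g y_h)\le Ch^3$, and $\tilde y_h$ is bounded in $L^2$ of its domain.

Let $\pi_h$ be the projection to $\overline\omega$ of the measure $h^{-3}\hW(\g y_h)\,dx$. Along a subsequence, $\pi_h$ converges weakly to a measure $\pi$ on $\overline\omega$. Apply Theorem \ref{gamma}(a) to an exhaustion of $\omega$. Along a further subsequence, $\tilde y_h$ converges to an isometric immersion $u$, in $H^1$ above each compact subset of $\omega$. Let $q=\frac1{24}Q_2(\mathrm{II}_u)$. Part (a) on a disc $B\Subset\omega$ gives $\pi(\overline B)\ge\int_Bq\,dx'$. Hence $\pi\ge q\,dx'$. Since $|\g^2u|=|\mathrm{II}_u|$, it follows that $u\in H^2(\omega)$.

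Take $z_h$ from part (b) with $\omega'=\omega$, and restrict it to $\O_h$. The difference $\tilde y_h-\tilde z_h$ is bounded in $L^2$ and tends to zero above compact subsets of $\omega$. So it tends to zero in $L^1$, and $h^{-3}\ell(y_h-z_h)\to0$. Now $\hI(y_h)\le\hI(z_h)$ and $\O_h\subset\Pi_h$ yield $\pi(\overline\omega)\le\int_\omega q\,dx'$. Therefore $\pi=q\,dx'$.

In particular $\pi$ has no atoms. If $x_h'\to x_0'$, then $\limsup\pi_h(B_h(x_h'))\le\pi(\overline{B_r(x_0')})$ for every $r>0$. Letting $r\to0$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $y_h$ minimize $\hI$. The map $X\mapsto h^{-1}y_h(hX)$ has the same gradient. It minimizes the truncated energy on the $K$-regular domain $h^{-1}\O_h$, with a body force bounded by $Mh^3$. Proposition \ref{nonc} holds for every sequence of plates, loads and minimizers. So the quantity $\varepsilon$ in Proposition \ref{reg} tends to zero as $h\to0$, uniformly in these and in the center. For small $h$, every minimizer of $\hI$ is therefore $C^{1,\alpha}$ on $\overline\O_h$, with $d(\g y_h)\le\min\{\eta,\eta_0\}$ and $\det\g y_h\ge\frac12$. Lemma \ref{remove} completes the proof.
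\end{proof}

\end{document}
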